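\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\Ex}{\mathbb E}
\newcommand{\E}{\mathcal E}
\newcommand{\e}{\epsilon}
\title{The smallest designs in almost all Johnson schemes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A {\it $t$-design} is a family of $k$-subsets of a $v$-set which covers all $t$-subsets equally often. Its number of blocks has to satisfy certain divisibility conditions.

We prove that these conditions are sufficient, for all $2\le t<k\le v/2$, as soon as the number of blocks is at least $C^t\binom vt\log^3v/k$, where $C$ is an absolute constant. For fixed $t$, this is smaller than the number of constraints by a factor of $k$, up to logarithms.

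It follows that, for fixed $t$ and every $v$, the divisibility conditions are sufficient {\it with no assumption on the number of blocks}, except for $v^{o(1)}$ values of $k$. For all other $k$ we thus obtain the exact size of the smallest design. The proof also gives small orthogonal arrays over any alphabet. It rests on an exact rounding theorem for low-degree polynomials on finite homogeneous spaces.
\end{abstract}

\section{Introduction}

How small can a design in a symmetric space be? Eidelstein and Samorodnitsky \cite{ES} bound its size from below by a spectral argument, which applies to Riemannian symmetric spaces and to association schemes. We determine the minimum itself, for fixed strength and almost all parameters, in one of their main examples. This is the Johnson scheme $\binom{[v]}k$ of $k$-subsets of $[v]=\{1,\ldots,v\}$. Here the first $t+1$ eigenspaces of the Laplacian span the polynomials of degree at most $t$, and designs take their classical form \cite{Delsarte}.

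\begin{definition}
A {\it $t$-$(v,k,\lambda)$ design} is a family of $k$-subsets of $[v]$, called blocks, such that each $t$-subset lies in exactly $\lambda$ blocks. It is {\it simple} if no block is repeated. A positive integer $b$ is {\it admissible} if all the numbers
$$
\lambda_r=b\binom kr\Big/\binom vr,\qquad 0\le r\le t,
$$
are integers.
\end{definition}

In a design with $b$ blocks each $r$-set lies in $\lambda_r$ blocks, so $b$ is admissible. The admissible numbers are the multiples of
$$
b_0(t,v,k)=\mathop{\rm lcm}_{0\le r\le t}\ \frac{\binom vr}{\gcd\left(\binom vr,\binom kr\right)}.
$$
Our main result says that there is almost never another obstruction.

\begin{theorem}\label{thm:almost}
Fix $t\ge2$. For every $v$, the following holds for all $t<k<v-t$, with at most $\exp\left(O_t(\log v/\log\log v)\right)=v^{o(1)}$ exceptions.

Every admissible $b$ is the number of blocks of a $t$-design in $\binom{[v]}k$, and of a simple one if $b\le\binom vk$. In particular, the smallest $t$-design has exactly $b_0(t,v,k)$ blocks.
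\end{theorem}

This is a consequence of a bound which is uniform in all the parameters.

\begin{theorem}\label{thm:johnson}
There is an absolute constant $C$ with the following property. Let $2\le t<k\le v/2$, and let
$$
b^*=C^t\cdot\frac{\log^3v}{k}\cdot\binom vt .
$$
Then for every admissible $b\ge b^*$ there is a $t$-design in $\binom{[v]}k$ with $b$ blocks. If also $k\ge Ct\log^2v$ and $b\le\binom vk-b^*$, there is a simple one.
\end{theorem}

There is a counterpart in the Hamming scheme. An {\it orthogonal array} of strength $t$ and index $\lambda$ is a family of $\lambda q^t$ words in $[q]^n$, possibly with repetitions, in which any $t$ coordinates show each pattern $\lambda$ times.

\begin{theorem}\label{thm:hamming}
There is an absolute constant $C$ such that, for all $q\ge2$ and $2\le t\le n$, an orthogonal array of strength $t$ in $[q]^n$ exists for every integer index $\lambda\ge C^t\binom n{t-1}\log^3(nq)$.
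\end{theorem}

The closest earlier result is due to Kuperberg, Lovett and Peled. It follows from \cite[Theorem 1.4]{KLP} that, for an absolute constant $c$, a simple design with $b$ blocks exists whenever $b$ is admissible and
\begin{equation}\label{klp}
\min\left(b,\tbinom vk-b\right)\ge(cv/t)^{ct}.
\end{equation}
They also obtain orthogonal arrays of size $(cqn/t)^{ct}$; see \cite{HS} for an explicit construction. Sufficiency of the divisibility conditions for very large $b$, with repeated blocks, goes back to Graver and Jurkat \cite{GJ} and to Wilson \cite{W73}. Sufficiency for all $b$, when $k$ is fixed and $v$ is large, was proved by Wilson \cite{W75} for $t=2$ and by Keevash \cite{Keevash} in general; see also \cite{GKLO}. These theorems concern block sizes which are very small compared with $v$, and Theorem~\ref{thm:almost} is complementary to them.

\subsection{Discussion}

For fixed $t$ we always have $b_0=O(v^t)$. To reach the smallest admissible size, one therefore needs an existence theorem which works below the number $\binom vt$ of equations. Even for designs with arbitrary positive weights, Carath\'eodory's theorem only gives $\binom vt$ blocks.

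We get below this number by filling in the $b\times v$ incidence matrix one column at a time, as in Baranyai's theorem \cite{Baranyai}. A new column has to satisfy only about $\binom v{t-1}$ linear equations, and these have an explicit fractional solution. If the rows built so far resemble a random sample, we can round this solution with no error at all. The rounding is itself random, and has subgaussian increments. This is what keeps the rows close to a random sample through all $v$ columns.

\medskip\noindent{\bf Scope}:
\begin{itemize}
\item For fixed $t$ and $\delta>0$, the smallest design has at least $\binom vt v^{-\delta}$ blocks for all but $v^{1-\delta+o(1)}$ values of $k$ (see Section~\ref{sec:johnson}). So the typical minimum is $v^{t-o(1)}$, far above the bound $\binom v{\lfloor t/2\rfloor}$ of \cite{RW}.
\item Some exceptions in Theorem~\ref{thm:almost} are unavoidable, as the nonexistence of projective planes of certain orders shows. The theorem says nothing about Steiner systems.
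\item For $t=2$ and $k$ proportional to $v$ we have $b^*=O(v\log^3v)$, while Fisher's inequality requires $b\ge v$. In general $b$ blocks carry about $bk\log(v/k)$ bits, which suggests $\binom vt/k$, up to logarithms, as the limit for random constructions. We do not claim a matching nonexistence theorem.
\item In the Hamming scheme the divisibility conditions are weak, and Theorem~\ref{thm:hamming} does not determine the smallest array.
\end{itemize}

Several ingredients of the proof are borrowed. Rounding one binary digit at a time is from \cite{LSV}. Fourier inversion is used to find exact or nearly exact solutions of integer systems in \cite{KLP,HR,FS,BDM}. The representative lists defined below are a one-sided version of sparsifiers of abelian Cayley graphs, for which see \cite{BKMT}. Lemma~\ref{lem:sample} uses the PAC-Bayesian method, as in \cite{Oliveira}. The packing estimate in Section~\ref{sec:sign} imitates the dual Sudakov inequality \cite{PT}. The cube relations of Section~\ref{sec:schemes} are versions of the null designs of \cite{GJ,W73}.

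\section{Homogeneous spaces}

\subsection{Preliminaries}

We write $\|z\|$ for the distance from $z$ to the nearest integer, so that $4\|z\|^2\le\sin^2\pi z\le\pi^2\|z\|^2$. The Euclidean norm is $|\cdot|$, and logarithms are natural.

Throughout this section we fix $D\ge1$, $0<\eta_0\le1/100$, and $\Lambda\ge\max(\log D,\log(1/\eta_0))$. We assume that $\Lambda$ exceeds a suitable absolute constant. Set
$$
\ell=\lceil10\Lambda\rceil,\qquad \beta_\eta=100D\Lambda/\eta^2,\qquad \beta=\beta_{\eta_0}.
$$

\begin{definition}
A {\it system} consists of the following data.
\begin{enumerate}
\item A finite set $\Omega$ and a family $\mathcal M$ of at most $D$ functions $\Omega\to\{0,1\}$, called monomials. They are permuted by a group acting transitively on $\Omega$.
\item A surjection $\Omega\to X$. We let $\mu$ be the image of the uniform probability measure.
\item A subfamily of monomials which factor through $X$, containing the constant $1$. We let $P\subseteq\R^X$ be its real span, and $L$ its integer span. Thus $L$ is a full-rank lattice in $P$.
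\end{enumerate}
We require the following {\it lifting property}. For every $Y\subseteq X$ with $|Y|\le e^\Lambda$ there is $Y'\subseteq X$, with $|Y'|\le e^{10\Lambda}$, such that whenever $\theta\in P$ satisfies $\|\theta\|\le2\eta_0$ on $Y'$, some $y\in L$ satisfies $|\theta-y|\le2\eta_0$ at every point of $Y$.
\end{definition}

The {\it energy} of $\theta:\Omega\to\R/\Z$ is $\E(\theta)=\Ex_{\omega\in\Omega}\sin^2\pi\theta(\omega)$. Given a list $(A_i)_{i\in I}$ of points of $X$, possibly with repetitions, we abbreviate $\theta(A_i)$ to $\theta_i$, and we refer to the list by its index set.

\begin{definition}
A list $I$ is {\it even} if $\sum_{i\in I}y_i$ is even for all $y\in L$. It is {\it representative} if
$$
\sum_{i\in I}\|\theta_i\|^2\ge100\,\ell\beta\,\E(\theta)\qquad\mbox{for all $\theta\in P$ with }\E(\theta)\ge1/\beta .
$$
\end{definition}

A list which contains a representative list is representative.

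We use two standard facts. The first is Pr\'ekopa's theorem \cite{Prekopa}: integrating a log-concave function over some of its variables gives a log-concave function. The second is the entropy inequality
$$
\int g\,d\nu\le {\rm KL}(\nu\,|\,\gamma)+\log\int e^g\,d\gamma,
$$
where $\nu,\gamma$ are probability measures, $g$ is bounded and measurable, and ${\rm KL}$ is relative entropy.

\medskip\noindent{\bf A random polynomial with small values}

The next lemma is the only place where the group is used. An element of the torus $\mathcal G=(\R/\Z)^{\mathcal M}$ defines a function $\Omega\to\R/\Z$, as the vector of coefficients of a combination of monomials. We represent each $\theta\in P$ by one such vector. For $\Phi=(\phi_1,\ldots,\phi_\ell)\in\mathcal G^\ell$ we write $\Phi+\theta=(\phi_1+\theta,\ldots,\phi_\ell+\theta)$.

\begin{lemma}\label{lem:noise}
Let $e^{-2\Lambda}\le\eta\le1/2$. There is a random $\Phi\in\mathcal G^\ell$ for which (a) and (b) below hold. Also, (c) holds.
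\begin{enumerate}
\item[(a)] For each $\omega\in\Omega$, with probability at least $1-e^{-16\Lambda}$, more than half of the indices $s$ satisfy $\|\phi_s(\omega)\|\le\eta$.
\item[(b)] For all $\theta\in P$ and all bounded measurable $g$,
$$
\Ex\,g(\Phi+\theta)\le\ell\beta_\eta\,\E(\theta)+\log\Ex\,e^{g(\Phi)}.
$$
\item[(c)] If $\theta\in P$ and $\E(\theta)\le1/\beta_\eta$, then $\|\theta\|\le2\eta$ everywhere.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\phi$ have density $e^{-\beta_\eta\E(\phi)}/Z_\eta$ with respect to the Haar probability measure on $\mathcal G$, and let $\phi_1,\ldots,\phi_\ell$ be independent copies of $\phi$.

If all the coefficients of $\phi$ are within $1/(\pi D\sqrt{\beta_\eta})$ of zero, then $\beta_\eta\E(\phi)\le1$. Hence $-\log Z_\eta\le D\log(5D\sqrt{\beta_\eta})\le4D\Lambda$. The relative entropy of the law of $\phi$ with respect to Haar measure is nonnegative, which gives $\beta_\eta\,\Ex\,\E(\phi)\le4D\Lambda$. By transitivity, $\Ex\sin^2\pi\phi(\omega)$ does not depend on $\omega$, and so equals $\Ex\,\E(\phi)$. Markov's inequality now gives
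$$
\Pr\left[\|\phi(\omega)\|>\eta\right]\le1/100 .
$$
So (a) fails with probability at most $2^\ell100^{-\ell/2}\le e^{-16\Lambda}$.

We have $\frac12\left(\sin^2(x+y)+\sin^2(x-y)\right)\le\sin^2x+\sin^2y$, and $\phi$ has the same law as $-\phi$. Therefore the relative entropy of the law of $\phi+\theta$ with respect to that of $\phi$ is
$$
\beta_\eta\,\Ex\left[\E(\phi+\theta)-\E(\phi)\right]\le\beta_\eta\,\E(\theta).
$$
This and the entropy inequality give (b).

For (c), suppose $\|\theta(\omega)\|>2\eta$. Apply the entropy inequality to a single copy of $\phi$, with $g$ equal to twice the indicator of $\{\|\phi(\omega)\|>\eta\}$. We get $1.98\le1+\log(1+e^2/100)$, which is false.
\end{proof}

\subsection{The rounding theorem}

Let $\xi$ be a random string in $\{0,1\}^S$, with $S\ge2$. A {\it history} is an initial segment $u$ which $\xi$ has with positive probability. If its length is $j<S$, let $p(u)=\Pr[\xi_{j+1}=1\mid u]$, and call $u$ {\it open} if $0<p(u)<1$. We assume that $1/S\le p(u)\le1-1/S$ for open $u$.

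For each length $j$ at which open histories exist, suppose we are given a system $(X_j,\mu_j,P_j,L_j)$ and a map $u\mapsto A(u)\in X_j$ on these histories. We assume that, for some $\alpha>0$, all such $j$, and all $f:X_j\to[0,1]$,
\begin{equation}\label{alpha}
\Ex\left[f(A(u))\,p(u)(1-p(u))\right]\ge\alpha\,\Ex_{\mu_j}f,\qquad u=(\xi_1,\ldots,\xi_j).
\end{equation}
Histories which are not open contribute zero to the left side.

\begin{theorem}\label{thm:round}
There is an absolute constant $C_1$ such that the following holds. Let $b,S\le e^\Lambda$ and
$$
b\ge C_1\frac{D\Lambda^3}{\alpha\eta_0^2}.
$$
Then there is a random $b\times S$ matrix $(x_{ij})$, whose rows lie in the support of $\xi$, with two properties.
\begin{enumerate}
\item With probability at least $3/4$, the following holds for all $j$. Let $u_i$ consist of the first $j$ entries of row $i$. If
\begin{equation}\label{integral}
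\sum_{i:\,u_i\ {\rm open}}y(A(u_i))\,p(u_i)\in\Z\qquad\mbox{for all }y\in L_j,
\end{equation}
then none of these sums changes when $p(u_i)$ is replaced by $x_{i,j+1}$.
\item Any two given rows coincide with probability at most $\left(\max_u\Pr[\xi=u]\right)^{1/(8\log S)}$.
\end{enumerate}
\end{theorem}

We rely on two facts about representative lists, to be proved in the next two subsections. The first tells us how to recognize them.

\begin{lemma}\label{lem:sample}
There is an absolute constant $C_2$ such that the following holds in any system. Let $m\ge C_2D\Lambda^3/\eta_0^2$. Let $(A_i)_{i\in U}$ be a random list of at most $e^\Lambda$ points, such that
$$
\Ex\exp\Big(m\,\Ex_\mu f-\sum_{i\in U}f(A_i)\Big)\le2\qquad\mbox{for every }f:X\to[0,1].
$$
Then the list is representative with probability at least $1-e^{-2\Lambda}$.
\end{lemma}

The second says that they can be split exactly in half, in a nearly random way.

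\begin{lemma}\label{lem:sign}
Let $I$ be a representative list with $|I|\le e^\Lambda$.
\begin{enumerate}
\item[(a)] Every homomorphism $L\to\Z$ is an integer combination of the evaluations $y\mapsto y_i$, $i\in I$.
\item[(b)] If $I$ is even, then the set $\Sigma$ of all $\e\in\{-1,1\}^I$ such that $\sum_i\e_i\theta_i=0$ for every $\theta\in P$ is nonempty. A uniformly random $\e\in\Sigma$ satisfies
\begin{equation}\label{signs}
\Ex\,\e_i=0,\qquad|\Ex\,\e_i\e_{i'}|\le\tfrac12\quad(i\ne i'),\qquad \Ex\,e^{\langle a,\e\rangle}\le e^{C_0|a|^2}\quad(a\in\R^I),
\end{equation}
where $C_0\ge1$ is an absolute constant.
\end{enumerate}
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:round}]
Split the rows into three fixed classes, each of size at least $b/4$. All the non-random choices below follow some fixed rule, so the process has finitely many outcomes.

\medskip\noindent{\bf The construction.}
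Suppose $j$ columns have been built. Put $x_i=p(u_i)$, and put $A_i=A(u_i)$ for the open rows. We will round $x$ to a zero-one vector, which becomes column $j+1$.

At any moment, call row $i$ {\it unfinished} if $0<x_i<1$, and let $U_1,U_2,U_3$ be the sets of unfinished rows in the three classes. Only unfinished rows are ever changed. Call the column {\it sound} if (\ref{integral}) holds and $U_1,U_2,U_3$ are all representative. The three sets only shrink, so a column which is sound at some moment was sound at all earlier moments. Every step which begins in a sound column will preserve the sums
\begin{equation}\label{sums}
\sum_{i:\,u_i\ {\rm open}}y(A_i)\,x_i,\qquad y\in L_j .
\end{equation}

In a preliminary step, change each unfinished $x_i$ by at most $\tau=1/(30bS)$, so that all the $x_i$ lie in $2^{-R}\Z$ for some $R\ge1$. In a sound column this can be done preserving (\ref{sums}). Indeed, these linear equations have integer coefficients, and they have an integer solution by Lemma~\ref{lem:sign}(a). So their dyadic solutions are dense among their real solutions.

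Then perform rounds $r=R,R-1,\ldots,1$. At the start of round $r$ all the $x_i$ lie in $2^{-r}\Z$. Let $O$ be the set of rows for which $2^rx_i$ is odd. A round consists of two {\it moves}, and a move on a set $J$ adds $2^{-r}\e_i$ to $x_i$ for each $i\in J$.

If the column is sound at the start of the round, the sums (\ref{sums}) are integers. Multiplying them by $2^r$ shows that $O$ is even. By Lemma~\ref{lem:sign}(a), reduced modulo $2$, there is $J_3\subseteq U_3$ such that
$$
J=U_1\cup(U_2\setminus O)\cup J_3
$$
is even. Then $J'=J\triangle O$ is even too. Both are representative, because $J\supseteq U_1$ and $J'\supseteq U_2$. We move on $J$ and then on $J'$, with fresh signs from Lemma~\ref{lem:sign}(b). This preserves (\ref{sums}).

If the column is not sound, we move on $O$ with independent uniform signs, and then on the empty set.

In both cases the rows in $O$ move once, and all other rows move twice or not at all. An unfinished row outside $O$ starts at distance at least $2^{1-r}$ from $\{0,1\}$. Hence every row which is about to move has $2^{-r}\le x_i\le1-2^{-r}$, and the round ends with all the $x_i$ in $2^{1-r}\Z\cap[0,1]$. Conditionally on the past, the signs of every move satisfy (\ref{signs}).

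\medskip\noindent{\bf The first property.}
Fix $j$ and a class. Let $U$ be the set of rows of this class which are unfinished at the start of round $1$ of column $j+1$. We will show that $U$ is representative with probability at least $1-e^{-2\Lambda}$. Since $3Se^{-2\Lambda}\le1/4$, this is enough.

Fix $f:X_j\to[0,1]$. For a history $u$ of length at most $j$, let $G(u)$ be the conditional expectation, given $u$, of the random variable on the left of (\ref{alpha}). We follow a number $M_i\in[0,1]$ for each row of the class. While one of the first $j$ columns is being rounded, and row $i$ has history $u$, set
$$
M_i=x_iG(u1)+(1-x_i)G(u0),
$$
omitting a term whose coefficient is zero. While column $j+1$ is being rounded, set
$$
M_i=\sigma f(A_i)\,x_i(1-x_i)
$$
for open rows, and $M_i=0$ for the others. Here $\sigma$ starts at $1$, and is multiplied by $(2^r-1)/(2^r-2)$ at each of the two moves of each round $r\ge2$. The product telescopes, and $\sigma\le4$. We stop at the start of round $1$. By the tower property, $M_i$ does not change between the end of one column and the start of the next.

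A move replaces $M_i$ by $\bar M_i+\delta_i\e_i$, where $\bar M_i$ and $\delta_i$ are determined by the past, and $\delta_i=0$ for rows which do not move. We claim that $M_i\le\bar M_i\le1$. In the first $j$ columns $\bar M_i=M_i$. In column $j+1$, a moving row has $x_i(1-x_i)\ge(2^r-1)4^{-r}$, and this quantity drops on average by $4^{-r}$. The increase of $\sigma$ makes up for the drop, proving the claim.

Let $\Psi=\sum_i(M_i+M_i^2)$. Its value $\Psi'$ after a move satisfies
$$
\Psi'\ge\Psi+\sum_i(1+2\bar M_i)\delta_i\e_i+\sum_i\delta_i^2 .
$$
Take $c_0=1/(9C_0)$. By (\ref{signs}), the conditional expectation of $e^{-c_0\Psi'}$ is at most $e^{-c_0\Psi}$. The preliminary steps change $\Psi$ by at most $3bS\tau\le1$ in total. Initially $\Psi\ge\frac14\alpha b\,\Ex_{\mu_j}f$, by (\ref{alpha}). When we stop, $\Psi\le2\sum_{i\in U}f(A_i)$. As $2c_0\le1$, we conclude that
$$
\Ex\exp\Big(\frac{c_0\alpha b}4\,\Ex_{\mu_j}f-\sum_{i\in U}f(A_i)\Big)\le e^{c_0}\le2 .
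$$
So Lemma~\ref{lem:sample} applies, provided $C_1\ge4C_2/c_0$.

\medskip\noindent{\bf The second property.}
Suppose rows $i\ne i'$ have the same open history $u$, and let $p=p(u)$. Consider
$$
N=x_ix_{i'}+\tfrac14x_i(1-x_i)+\tfrac14x_{i'}(1-x_{i'}).
$$
A move with step sizes $d,d'\ge0$ in these two rows changes $N$ on average by at most $\frac12dd'-\frac14(d^2+d'^2)\le0$, by (\ref{signs}). The preliminary step changes $N$ by at most $3\tau\le\frac14p(1-p)$. At the end of the column $N=x_ix_{i'}$. Therefore both rows receive a $1$ with probability at most
$$
p^2+\tfrac34p(1-p)=p\Big(1-\frac{1-p}4\Big)\le p^{1+1/(8\log S)}.
$$
The last step uses $1-p\ge\log(1/p)/(2\log S)$, which holds on $[1/S,1]$ by concavity of $1-e^{-z}$. The same bound holds for the bit $0$, with $1-p$ in place of $p$. Hence both rows equal a given string $u$ with probability at most $\Pr[\xi=u]^{1+1/(8\log S)}$. Summing over $u$ completes the proof.
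\end{proof}

\subsection{Lists with exponential lower tails are representative}

\begin{proof}[Proof of Lemma~\ref{lem:sample}]
Let $\eta$ run over the powers of $2$ in $[e^{-2\Lambda},1/2]$. There are at most $3\Lambda$ of them. For each $\eta$ take $\Phi$ from Lemma~\ref{lem:noise}, independent of the list. For $A\in X$, let $f_\Phi(A)$ be the fraction of the preimages $\omega$ of $A$ at which more than half of the numbers $\|\phi_s(\omega)\|$ exceed $2\eta$. Set
$$
g(\Phi)=m\,\Ex_\mu f_\Phi-\sum_{i\in U}f_\Phi(A_i).
$$
By Fubini's theorem and Markov's inequality, the list satisfies $\Ex_\Phi e^{g(\Phi)}\le e^{3\Lambda}$ for all $\eta$, except with probability $6\Lambda e^{-3\Lambda}\le e^{-2\Lambda}$. We show that such a list is representative.

Let $\theta\in P$ have energy $w\ge1/\beta$. By Lemma~\ref{lem:noise}(a), the mean of $f_{\Phi+\theta}(A)$ is at least $1/2$ if $\|\theta(A)\|>3\eta$, and at most $e^{-16\Lambda}$ if $\|\theta(A)\|\le\eta$. So Lemma~\ref{lem:noise}(b) gives
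$$
\frac m2\,\mu\{\|\theta\|>3\eta\}\le\#\{i\in U:\|\theta_i\|>\eta\}+1+\ell\beta_\eta w+3\Lambda .
$$
Multiply by $\eta^2$ and sum over $\eta$. For $0\le z\le1/2$ we have
$$
\sum_{\eta<z}\eta^2\le2z^2,\qquad\sum_{\eta<z/3}\eta^2\ge\frac{z^2}{36}-e^{-4\Lambda}.
$$
Hence
$$
\frac m2\Big(\frac w{36\pi^2}-e^{-4\Lambda}\Big)\le2\sum_{i\in U}\|\theta_i\|^2+300\,\ell D\Lambda^2w+2\Lambda .
$$
Since $w\ge1/\beta\ge e^{-3\Lambda}/(100\Lambda)$, the left side is at least $mw/1000$, and $2\Lambda\le\ell\beta w$. Both $\ell\beta$ and $\ell D\Lambda^2$ are $O(D\Lambda^3/\eta_0^2)$. So for large enough $C_2$ we obtain $\sum_i\|\theta_i\|^2\ge100\,\ell\beta w$.
\end{proof}

\subsection{Representative lists have exact signings}\label{sec:sign}

\begin{proof}[Proof of Lemma~\ref{lem:sign}]
Write $H(\theta)=\sum_{i\in I}\|\theta_i\|^2$. Since $I$ is representative, Lemma~\ref{lem:noise}(c) gives
\begin{equation}\label{gap}
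H(\theta)<100\,\ell\quad\Longrightarrow\quad\|\theta\|\le2\eta_0\mbox{ everywhere on }X.
\end{equation}

Suppose all the $\theta_i$ are integers. Applying (\ref{gap}) to the integer multiples of $\theta$, we see that $\theta$ is integer valued on $X$. Now apply the lifting property to a set of at most $D$ points on which restriction from $P$ is injective. It gives $\theta\in L$. Thus $L$ is exactly the set of $\theta\in P$ on which the evaluations are integers. In particular, restriction $P\to\R^I$ is injective, and the evaluations generate the lattice dual to $L$. This proves (a).

For (b), we regard $P$ as a subspace of $\R^I$, and normalize its Lebesgue measure so that $\T=P/L$ has measure $1$. Since $I$ is even, $\theta\mapsto e^{\pi{\bf i}\langle\e,\theta\rangle}$ is a character of $\T$ for every sign vector $\e$. It is trivial exactly when $\e\in\Sigma$. So, for $a\in\R^I$,
\begin{equation}\label{fourier}
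2^{-|I|}\sum_{\e\in\Sigma}e^{\langle a,\e\rangle}=\int_\T\prod_{i\in I}\cosh(a_i+\pi{\bf i}\theta_i)\,d\theta .
\end{equation}
We do not evaluate this integral. We show that a majorant of the integrand is concentrated on
$$
K=\{\theta\in P:|\theta_i|\le1/8\mbox{ for all }i\in I\}.
$$

\medskip\noindent{\bf A log-concave majorant.}
The function $4z^2+\log\cos\pi z$ is concave on $(-1/2,1/2)$, because $\pi^2>8$. Let $\log g$ agree with it on $[-1/4,1/4]$, and continue along the tangent lines to all of $\R$. Put $h(z)=e^{-4z^2}g(z)$. Then $g$ is even and log-concave, and $h(z)=\cos\pi z$ for $|z|\le1/4$. For $|z|\le1/2$ we have $h(z)\ge\max(\cos\pi z,\kappa)$, where $\kappa=h(1/2)\in(0,1)$. Let
$$
Z=\int_P\prod_ih(\theta_i)\,d\theta,\qquad F(\theta)=\prod_ih(\|\theta_i\|).
$$
We claim that for every $y\in\R^I$ and every nonempty closed convex $Q\subseteq P$,
\begin{equation}\label{convex}
\int_Q\prod_ih(\theta_i-y_i)\,d\theta\le Z\exp\Big(-4\min_{\theta\in Q}|\theta-y|^2\Big).
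\end{equation}
Let $\theta^*$ attain the minimum, and let $u=\theta^*-y$. By convexity, $|\theta-y|^2\ge|u|^2+|\theta-\theta^*|^2$ on $Q$. So the left side of (\ref{convex}) is at most
$$
e^{-4|u|^2}\int_Pe^{-4|\phi|^2}\prod_ig(\phi_i+u_i)\,d\phi .
$$
The last integral is an even function of $u\in\R^I$, and it is log-concave by Pr\'ekopa's theorem. So it is at most its value $Z$ at $u=0$, which proves (\ref{convex}).

The shortest vector of a half-space $\{\theta\in P:\pm\theta_i\ge1/8\}$ has $|\theta_i|=1/8>2\eta_0$. By (\ref{gap}), its squared length is at least $100\,\ell$. Hence
\begin{equation}\label{central}
\int_{P\setminus K}\prod_ih(\theta_i)\,d\theta\le2|I|e^{-400\ell}Z .
\end{equation}

\medskip\noindent{\bf Counting cells.}
For $y\in\Z^I$, let $Q_y=\{\theta\in P:|\theta_i-y_i|\le1/2\mbox{ for all }i\}$. These convex cells tile $P$, and $L$ permutes them by translation. The {\it height} of a nonempty cell is the minimum over it of $H(\theta)=|\theta-y|^2$. By (\ref{gap}) and the lifting property, every cell of height less than $100\,\ell$ is a translate of $Q_0$ by an element of $L$. We claim that for $r\ge100\,\ell$,
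\begin{equation}\label{cells}
\mbox{there are at most $4e^{3.1r}$ cells of height at most $r$, modulo $L$.}
\end{equation}

Let $B_r=\{\theta\in P:H(\theta)\le r\}$. Since $I$ is representative, $\ell\beta\,\E(\theta)\le r/100$ on $B_r$. Let $Y'$ be given by the lifting property for the points of the list. Consider $z^1,\ldots,z^N\in B_r$ such that the difference of any two has $\|\cdot\|>2\eta_0$ at some point of $Y'$.

Choose a preimage in $\Omega$ for each point of $Y'$, and use Lemma~\ref{lem:noise} with $\eta=\eta_0$. Let $W\subseteq\mathcal G^\ell$ be the event that the conclusion of part (a) of that lemma holds at all these preimages. Its probability is at least $1/2$. The translates $W+z^s$ are disjoint, since two majorities have a common index. So one of them, say $W+z$, has probability at most $1/N$. Apply part (b) of that lemma with $\theta=z$ to $\log N$ times the indicator of $W+z$. We get $\frac12\log N\le r/100+\log2$, that is, $N\le4e^{r/50}$.

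Now take the family $z^1,\ldots,z^N$ to be maximal. A cell $Q_y$ of height at most $r$ contains some $\theta\in B_r$. By maximality, $\|\theta-z\|\le2\eta_0$ on $Y'$ for some $z$ in the family. By the lifting property we may translate the cell by an element of $L$ so that $|\theta_i-z_i|\le2\eta_0\le0.02$ for all $i$. Then $|y_i-z_i|\le0.52$. This determines $y_i$ unless $\|z_i\|\ge0.48$, in which case it leaves at most two choices. There are at most $r/0.48^2\le4.4r$ such indices. So the number of cells is at most $2^{4.4r}N$, proving (\ref{cells}).

By (\ref{convex}) and (\ref{cells}), the cells not equivalent to $Q_0$ contribute at most
$$
Z\sum_{r\ge100\ell}4e^{3.1(r+1)}e^{-4r}
$$
to $\int_\T F$, where the sum is over integers. The set $K$ embeds in $\T$. Combining this with (\ref{central}), and writing $\delta=e^{-\Lambda}$, we have
\begin{equation}\label{conc}
(1-\delta)Z\le\int_KF\le Z,\qquad\int_{\T\setminus K}F\le\delta Z .
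\end{equation}

\medskip\noindent{\bf Conclusion.}
At $a=0$ the integrand in (\ref{fourier}) equals $F$ on $K$, and has absolute value at most $F$ elsewhere. Therefore
$$
2^{-|I|}|\Sigma|\ge(1-2\delta)Z>0 .
$$
Since $\Sigma=-\Sigma$, the signs have mean zero. Differentiating (\ref{fourier}) in $a_i$ and $a_{i'}$ at $a=0$ replaces two cosines by sines, and (\ref{conc}) gives
$$
|\Ex\,\e_i\e_{i'}|\le\frac{\tan^2(\pi/8)+\delta/\kappa^2}{1-2\delta}\le\frac12 .
$$
Finally, for real $s$ and $z$,
$$
|\cosh(s+\pi{\bf i}z)|^2=\cos^2\pi z+\sinh^2s\le h(\|z\|)^2\left(1+\kappa^{-2}\sinh^2s\right)\le h(\|z\|)^2e^{s^2/\kappa^2}.
$$
So (\ref{fourier}) and (\ref{conc}) give $\Ex\,e^{\langle a,\e\rangle}\le2e^{|a|^2/\kappa^2}$. This is of the required form when $|a|\ge1$. When $0<|a|<1$, symmetry and the power series of $\cosh$ give
$$
\Ex\,e^{\langle a,\e\rangle}=\Ex\cosh\langle a,\e\rangle\le1+|a|^2\,\Ex\cosh\langle a/|a|,\e\rangle\le1+2e^{1/\kappa^2}|a|^2 .
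$$
This completes the proof of (\ref{signs}).
\end{proof}

\section{Association schemes}\label{sec:schemes}

To apply Theorem~\ref{thm:round} in a scheme, we have to check the lifting property, inequality (\ref{alpha}), and the integrality condition (\ref{integral}). In both schemes below we take $\eta_0=2^{-t}/100$.

\subsection{The Johnson scheme}\label{sec:johnson}

We identify sets with their indicator vectors. Let $S=v$, and let $\xi$ be a uniformly random $k$-subset of $[v]$. A history of length $j$ is a set $A\subseteq[j]$, and
$$
p(A)=\frac{k-|A|}{v-j}.
$$
Open histories exist only for $j\le v-2$. They satisfy $1/v\le p\le1-1/v$, and they form the set
$$
X_j=\{A\subseteq[j]:0<k-|A|<v-j\}.
$$
Let $\Omega=\binom{[v-2]}{k-1}$, with the action of the symmetric group, and map it onto $X_j$ by $\omega\mapsto\omega\cap[j]$. The monomials are $x_T=\prod_{i\in T}x_i$ with $T\subseteq[v-2]$ and $|T|<t$, so we may take $D=t\binom v{t-1}$. Those with $T\subseteq[j]$ span $P_j$ and $L_j$.

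Given $A$, the event $\{j+1\in\xi,\ j+2\notin\xi\}$ has probability $p(1-p)\frac{v-j}{v-j-1}\le2p(1-p)$. Its unconditional probability is $\frac{k(v-k)}{v(v-1)}\ge\frac k{2v}$. Conditionally on this event, $A$ has law $\mu_j$. So (\ref{alpha}) holds with $\alpha=k/(4v)$.

\medskip\noindent{\bf The lifting property}

A {\it switch} either flips one coordinate, or exchanges two coordinates which have different values. An {\it $r$-cube} consists of the $2^r$ points obtained from one point by applying any subset of $r$ given switches on disjoint coordinates. A polynomial of degree less than $r$ has alternating sum zero over any $r$-cube. We need a local converse with integer coefficients.

Call a family $\mathcal F$ of subsets of $[j]$ {\it $a$-compressed} if its members have size at least $a$, and it is closed under two operations: replacing an element by a smaller absent one, and deleting an element from a member of size greater than $a$.

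\begin{lemma}\label{lem:cube}
Let $\mathcal F$ be $a$-compressed, and let $y:\mathcal F\to\Z$ have alternating sum zero over every $r$-cube contained in $\mathcal F$. Then $y$ is given by a polynomial of degree less than $r$ with integer coefficients.
\end{lemma}

\begin{proof}
For $r=0$ the assumption says that $y=0$. So let $r\ge1$. We may assume $a\ge0$, and we use induction on $j$.

If $j-a<r$, the polynomials $\prod_{i\notin A}(1-x_i)$, $A\in\mathcal F$, have degree less than $r$. Their matrix of values on $\mathcal F$ is unitriangular, so they generate all integer functions. This covers $j=0$.

Let $j-a\ge r$. The members avoiding $j$ form an $a$-compressed family on $[j-1]$. By induction we may subtract a polynomial, and assume that $y$ vanishes on them. Take an $(r-1)$-cube in $\mathcal F$ all of whose points contain $j$. If all these points have size greater than $a$, add the switch which flips $j$. Otherwise some point has size $a$, and so has at least $r$ zero coordinates. Each switch involves at most one of these. Hence some coordinate is zero on the whole cube, and we add the switch which exchanges it with $j$.

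In both cases we get an $r$-cube in $\mathcal F$, and $y$ vanishes on its new half. So $y$ has alternating sum zero on the original cube. The members containing $j$, with $j$ removed, form an $(a-1)$-compressed family. By induction $y=x_jy'$, where $y'$ has integer coefficients and degree less than $r-1$.
\end{proof}

\begin{lemma}
If $\Lambda\ge t\log v$, then $X_j$ has the lifting property.
\end{lemma}

\begin{proof}
Distances are Hamming distances. We can pass from $A\in X_j$ to $A_0\in X_j$ by $\max(|A\setminus A_0|,|A_0\setminus A|)$ switches on disjoint coordinates, using as many exchanges as possible. Any subset of these switches leads to a set whose size is between $|A|$ and $|A_0|$, and which therefore lies in $X_j$.

If the distance from $A$ to $A_0$ is at least $2t-1$, it follows that $A$ lies in a $t$-cube in $X_j$ whose other points are closer to $A_0$. Hence an element of $P_j$ is determined by its values within distance $2t-2$ of any one point.

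For $A_0\in X_j$ let
$$
\mathcal F(A_0)=\{A\in X_j:\ |A|\ge|A_0|-2t,\ \ |A\setminus A_0|\le2t\}.
$$
This family contains all the points of $X_j$ within distance $2t$ of $A_0$, and lies within distance $6t$ of $A_0$. If the coordinates are ordered so that $A_0$ comes first, it is $a$-compressed with $a=\max(k-v+j+1,\,|A_0|-2t)$.

Given $Y$, join a fixed base point of $X_j$ to each point of $Y$ by a path in $X_j$ of at most $j$ switches. Let $Y'$ be the union of $\mathcal F(A_0)$ over all the points $A_0$ of these paths. Then $|Y'|\le|Y|v^{6t+1}\le e^{10\Lambda}$.

Suppose $\theta\in P_j$ has $\|\theta\|\le2\eta_0$ on $Y'$, and let $y:Y'\to\Z$ be the nearest integer to $\theta$. The alternating sum of $y$ over a $t$-cube in $Y'$ is an integer of absolute value at most $2^{t+1}\eta_0<1$, so it is zero. By Lemma~\ref{lem:cube}, $y$ agrees on each $\mathcal F(A_0)$ with an element of $L_j$. The elements obtained at consecutive points of a path agree within distance $2t-2$ of either point, so they are equal. Thus a single element of $L_j$ agrees with $y$ on $Y$.
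\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:johnson}]
Take $\Lambda=\log b+t\log v$. Since $v\binom v{t-1}\le2t\binom vt$, Theorem~\ref{thm:round} applies as soon as
$$
b\ge C_3\,4^tt^2\cdot\frac1k\binom vt\cdot(\log b+t\log v)^3,
$$
for an absolute constant $C_3$. If $C$ is large enough, this holds at $b=b^*$, because $\log b^*=O(t\log C+t\log v)$. It then holds for all larger $b$.

Take a matrix for which the first conclusion of Theorem~\ref{thm:round} holds. Its rows are $k$-sets. We show, by induction on $j$, that every $T\subseteq[j]$ with $|T|\le t$ lies in exactly $\lambda_{|T|}$ rows. For $j=0$ this says $\lambda_0=b$.

Assume it for $j$, and let $A_i$ be the intersection of row $i$ with $[j]$. For $T\subseteq[j]$ of size $r<t$, the identity $(k-r)\lambda_r=(v-r)\lambda_{r+1}$ gives
$$
\sum_{i:\,T\subseteq A_i}p(A_i)=\frac{(k-r)\lambda_r-(j-r)\lambda_{r+1}}{v-j}=\lambda_{r+1}.
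$$
This is an integer, since $b$ is admissible. The rows which are not open have $p(A_i)=x_{i,j+1}\in\{0,1\}$. So (\ref{integral}) holds, and therefore $\sum_{i:\,T\subseteq A_i}x_{i,j+1}=\lambda_{r+1}$. This is the claim for $T\cup\{j+1\}$. At $j=v$ we have a design.

We turn to simple designs. The number $\binom vk$ is admissible, and the $k$-sets missing from a simple design form a design. So we may assume $b\le\frac12\binom vk$. By (\ref{klp}), we may also assume $b<(cv/t)^{ct}$. Since $\binom vk\ge2^k$, the second conclusion of Theorem~\ref{thm:round} bounds the probability of a repeated row by $b^2\,2^{-k/(8\log v)}$. For $k\ge Ct\log^2v$ and large $C$, this is at most $1/4$. So we obtain a simple design with probability at least $1/2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:almost}]
By inclusion and exclusion, replacing each block by its complement preserves designs, and the admissible numbers for $k$ and $v-k$ are the same. So let $k\le v/2$. Discarding $O_t(\log^2v)$ values, we may assume $k\ge Ct\log^2v$.

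Let $g=\gcd\left(\binom vt,\binom kt\right)$ and $Q=C^t\log^3v$. Every admissible number is a multiple of $\binom vt/g$. If $k\ge gQ$, every admissible number is therefore at least $b^*$. This applies to $b$, and also to $\binom vk-b$ when it is positive. The conclusion then follows from Theorem~\ref{thm:johnson}, the case $b=\binom vk$ being trivial.

It remains to count the $k$ with $k<gQ$. Put $g_i=\gcd\left(\binom vt,k-i\right)$ for $0\le i<t$. Since $g$ divides $k(k-1)\cdots(k-t+1)$, it divides $g_0\cdots g_{t-1}$. Any two of the $g_i$ have greatest common divisor less than $t$. So their least common multiple $N$ is at least $g/t^{t^2}$.

The tuple $(g_0,\ldots,g_{t-1})$ determines $k$ modulo $N$, and we have $k<t^{t^2}QN$. Hence each tuple arises from at most $t^{t^2}Q+1$ of the values of $k$ being counted. The $g_i$ are divisors of $\binom vt$, so by the divisor bound there are only $\exp\left(O_t(\log v/\log\log v)\right)$ tuples.
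\end{proof}

The same count shows that $g>v^\delta$ for at most $v^{1-\delta+o(1)}$ values of $k$. For all other $k$ we have $b_0\ge\binom vtv^{-\delta}$, as stated in the introduction.

\subsection{The Hamming scheme}

\begin{proof}[Proof of Theorem~\ref{thm:hamming}]
Let $b=\lambda q^t$, $S=nq$ and $\Lambda=\log b+t\log(nq)$. Let $\xi$ be a uniformly random word of $[q]^n$, with each symbol written as its indicator vector of $q$ bits.

Consider the bit which says whether symbol $j+1$ equals $a$. A history is open exactly when $a<q$ and this symbol is not one of $1,\ldots,a-1$. In that case $p=1/(q-a+1)$. We map the history to its first $j$ symbols, and take $\Omega=X=[q]^j$, with the group permuting the alphabet in each coordinate. The monomials are the indicators of prescribed values on fewer than $t$ coordinates, and all of them are used to span $P$ and $L$. So we may take
$$
D=\sum_{r<t}\binom nrq^r\le2^tq^{t-1}\binom n{t-1}.
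$$
The history is open with probability $(q-a+1)/q$, independently of the first $j$ symbols. Hence (\ref{alpha}) holds with $\alpha=1/(2q)$.

For the lifting property, join a base point to each point of $Y$ by a path of at most $j$ single-symbol changes. Let $Y'$ consist of all points within distance $t$ of these paths, so that $|Y'|\le|Y|\,n(nq)^t\le e^{10\Lambda}$. Suppose $\theta\in P$ has $\|\theta\|\le2\eta_0$ on $Y'$, and let $y$ be the nearest integer to $\theta$. As before, $y$ has alternating sum zero over every cube in $Y'$ obtained by letting $t$ coordinates take two values each.

On the ball of radius $t-1$ around the base point, $y$ agrees with some $y'\in L$. This is because the monomials whose prescribed values all differ from those of the base point are unitriangular on this ball. If $y=y'$ on the ball of radius $t-1$ around a point of a path, the cube relations give $y=y'$ on the ball of radius $t$. That ball contains the ball of radius $t-1$ around the next point. So $y=y'$ on $Y$.

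Theorem~\ref{thm:round} thus applies when $\lambda\ge C_4\,8^t\binom n{t-1}\Lambda^3$, for an absolute constant $C_4$. This follows from our assumption if $C$ is large. Take a matrix for which the first conclusion of that theorem holds.

Suppose, inductively, that each pattern on $r\le t$ of the first $j$ coordinates occurs in $b/q^r$ rows. Suppose also that, for $r<t$, exactly $b/q^{r+1}$ of these rows have received each of the values $1,\ldots,a-1$ in coordinate $j+1$. Then $(q-a+1)b/q^{r+1}$ of them remain, and the sum of $p$ over them is the integer $b/q^{r+1}$. So (\ref{integral}) holds, and exactly $b/q^{r+1}$ of them receive the value $a$. For $a=q$ this is automatic. At the end of the induction the rows form an orthogonal array of strength $t$.
\end{proof}

\end{document}
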